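# The symplectic nature of isomonodromy without genericity assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that isomonodromic deformations and the irregular Riemann–Hilbert map are symplectic for every connected complex reductive group, in every genus, and for arbitrary formal types. The poles may be ramified, have several levels, and be resonant. In genus zero we also construct the tau function and, under a condition that always holds for $GL_n$, a Hamiltonian description.

## 1. Previous results

Boalch [B1, Theorems 6.1 and 7.1] proved that the monodromy map is symplectic and that the equations of Jimbo, Miwa and Ueno [JMU] define a flat symplectic connection. He works with $GL_n$ on $\mathbb P^1$. Every leading coefficient must have distinct eigenvalues (modulo $\mathbb Z$ at simple poles). The strongest later results I know are these.

* **Comparison of the two symplectic forms.** Krichever [K] treated $GL_n$ in any genus, and Boalch [B2] treated reductive groups. Both assume regular semisimple leading terms at irregular poles.
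* **Stokes data alone.** Boalch [B3] and Boalch–Yamakawa [BY] constructed quasi-Hamiltonian forms on spaces of Stokes data of arbitrary type. These are invariant under admissible deformations; see [B3] and [DRY, §1]. Agreement with the form on connections is anticipated in [B3] for unramified types.
* **Connections alone.** Inaba–Saito [IS] treated unramified $GL_n$-connections in any genus. Bremer–Sage [BS] treated a generic ramified class in genus zero. Inaba [I] constructed the isomonodromic foliation and a closed two-form for *generic* ramified $GL_n$-connections in any genus, noting that he does not establish the Riemann–Hilbert correspondence. The recent work [IK] also assumes generic ramification.
* **Hamiltonians and tau functions in genus zero.** Yamakawa [Y] treated unramified connections for reductive groups; see also [BHH]. Bertola–Mo [BM] constructed tau functions for non-diagonalisable leading terms under a genericity condition. Its, Lisovyy and Prokhorov [ILP] extended the tau differential to the monodromy directions. They conjectured that its differential is the symplectic form on monodromy data, and [BK] proves this for Fuchsian systems.

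What is new here is the comparison formula (5) for arbitrary formal types, the resulting symplectic isomonodromy theorem on the connection side, and the genus-zero theory for arbitrary ramified types. To my knowledge these are new already for $GL_n$.

## 2. Definitions and results

Let $G\subset GL_n(\mathbb C)$ be connected reductive. Fix a Cartan subalgebra $\mathfrak t\subset\mathfrak g$ and a nondegenerate invariant symmetric form $(\,,)$. In a frame a connection is $d-A$, and we write
$$\nabla\xi=d\xi-[A,\xi],\qquad F[A]=FAF^{-1}+dF\,F^{-1}.$$
With $E(y)=(e^y-1)/y$ one has
$$(\exp\xi)[A]-A=E(\operatorname{ad}\xi)\nabla\xi. \tag{1}$$
In families, $d$ is the differential along the curve, $\delta$ is the differential along the parameters, and $D=d+\delta$.

### Deformation parameters

Let $\mathcal B$ be a connected complex manifold. Take a holomorphic family over $\mathcal B$ of compact connected curves of genus $g$, with $m\ge1$ disjoint sections $a_i$, the poles. At each pole fix the following data; we usually omit the index $i$.

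* A fibre coordinate $z$ vanishing at the pole, an integer $r\ge1$, and $\sigma\in G$ with $\sigma^r=1$. Put $w=z^{1/r}$ and $\zeta=e^{2\pi\mathrm i/r}$. A function or form $y$ is *equivariant* if $y(\zeta w)=\sigma^{-1}y(w)\sigma$.
* An equivariant $Q=\sum_{k=1}^{k_0}Q_kw^{-k}$, with $Q_k:\mathcal B\to\mathfrak t$ holomorphic. For each root $\alpha$, the pole order $k_\alpha\ge0$ of $\alpha(Q)$ must be constant on $\mathcal B$. This is the admissibility condition of [B3].

Let $H$ be the centraliser of $Q$, with Lie algebra $\mathfrak h=\mathfrak g_0$. For $k\ge1$ let $\mathfrak g_k$ be the sum of the root spaces with $k_\alpha=k$. The $\mathfrak g_k$ are mutually orthogonal and stable under $H$ and $\sigma$. On $\mathfrak g_k$ we have $\operatorname{ad}Q_j=0$ for $j>k$, and $\operatorname{ad}Q_k$ is invertible if $k\ge1$.

### Framed connections

Consider a holomorphic $G$-bundle with connection on a punctured fibre. An *adapted frame* at a pole is a holomorphic frame $\mathbf e$ over a punctured $w$-disc, with $\mathbf e(\zeta w)=\mathbf e(w)\sigma$, in which
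$$A=dQ+B(w)\frac{dz}z,\qquad B\text{ holomorphic at }0,\qquad \Lambda:=B(0)\in\mathfrak h. \tag{2}$$
Two adapted frames are equivalent if their ratio is $1+O(w)$. A *framed connection* has a chosen equivalence class at each pole.

It is *nonresonant* if $j/r-\operatorname{ad}\Lambda$ is injective on $\{y\in\mathfrak h: yw^j\text{ is equivariant}\}$ for every $j\ge1$ and every pole. A *family* over a complex manifold $S$ includes a holomorphic map $S\to\mathcal B$, and locally has adapted frames holomorphic in $s\in S$.

### The two-form

Extend the adjoint de Rham complex across the poles to a complex $\mathcal C^0\to\mathcal C^1$ by taking, in an adapted frame, the equivariant elements of
$$\mathcal C^0:\ \bigoplus_{k\ge0}w^{k+1}\mathfrak g_k\{w\},\qquad 
\mathcal C^1:\ \big(w^{-1}\mathfrak h\{w\}\oplus\mathfrak h^\perp\{w\}\big)dw .$$
Smooth forms that lie in $\mathcal C^\bullet$ near the poles (two-forms vanishing there) give a fine resolution. So the hypercohomology $\mathbb H^1=\mathbb H^1(\mathcal C^\bullet)$ is represented by such closed one-forms. It carries the Atiyah–Bott pairing
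$$\langle\phi,\psi\rangle=\frac1{2\pi\mathrm i}\int(\phi\wedge\psi).$$

Given a family, let $D-A-\Xi$ be a smooth connection on the total space, away from the poles, that restricts to $\nabla$ on the fibres. Here $\Xi$ is its parameter part. For $u\in T_sS$ put
$$\phi_u=\delta_uA-\nabla\Xi_u. \tag{3}$$
This is a mixed curvature component, so it is independent of frame and coordinates. It satisfies $\nabla\phi_u=0$.

We call this connection an *extension* if, near each pole, in the coordinates $(z,s)$ and an adapted frame, $\Xi-\delta Q$ is holomorphic and $O(w)$, and every $\phi_u$ lies in $\mathcal C^1$. For an extension define
$$\kappa(u)=[\phi_u]\in\mathbb H^1,\qquad \Omega(u,v)=\langle\kappa(u),\kappa(v)\rangle. \tag{4}$$
A family is *isomonodromic* if it has a flat holomorphic extension. This is the Lax equation $\delta A=\nabla\Xi$ of [JMU], with the "good framings" of [B1].

**Theorem A.** *The following hold for all framed connections, resonant or not.*

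(a) *The pairing on $\mathbb H^1$ is nondegenerate. For every family, $\Omega$ is a well-defined closed holomorphic two-form. Vectors tangent to isomonodromic subfamilies lie in its kernel.*

(b) *Locally on the base of every family,*
$$-2\pi\mathrm i\,\Omega=\omega+\sum_i\varpi_i. \tag{5}$$
*Here $\omega$ is the pullback of the quasi-Hamiltonian form of [B3, BY] on Stokes data, and $\varpi_i$ depends only on the formal normal form at $a_i$. Both are given explicitly in (9).*

(c) *Let $\mathcal B$ be simply connected. Every framed connection over $b_0\in\mathcal B$ extends to an isomonodromic family over all of $\mathcal B$, unique up to isomorphism. If the initial connection varies over $S$, then locally on $S$ these form a family over $S\times\mathcal B$, and its two-form is pulled back from $S$.*

**Theorem B.** *Nonresonant framed connections have a fine moduli manifold $\mathcal M\to\mathcal B$. With the form $\Omega$ it is a locally trivial holomorphic symplectic fibre bundle, of fibre dimension*
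$$(2g-2+m)\dim G+\sum_i\Big(\dim\mathfrak h_i^{\sigma_i}+\frac1{r_i}\sum_\alpha k_{i,\alpha}\Big).$$
*The kernel of $\Omega$ is a complete flat symplectic Ehresmann connection, whose horizontal sections are exactly the isomonodromic families.*

*Every meromorphic $G$-connection on a compact curve admits a nonresonant framing by frames meromorphic in $w$, for suitable $(r,\sigma,Q)$.*

On the locus in a fibre $\mathcal M_b$ where the $\Lambda_i$ are fixed, the $\varpi_i$ vanish. This locus is a level set of the quasi-Hamiltonian moment map. The restriction of $\omega$ to such a level set defines the symplectic form of the wild character variety. So (5) says that the Riemann–Hilbert map is symplectic, up to the factor $-2\pi\mathrm i$, for every formal type.

The spaces of [B1] are the case $G=GL_n$, $g=0$, $r=1$ with regular leading terms, restricted to trivial bundles and to diagonal $\Lambda$ at simple poles.

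### Genus zero

Let the curve be $\mathbb P^1$, with finite poles and $z=x-a$. At each pole choose a cocharacter $\nu$ of $G$ such that $\zeta^\nu=\sigma$ and the eigenvalues of $\operatorname{ad}\nu$ lie in $[-r,r]$. One exists, because $\nu/r$ can be translated by coroots into an alcove at the origin.

The frames $\mathbf ew^{-\nu}$ extend the bundle over $\mathbb P^1$. Let $\mathcal M^*\subset\mathcal M$ be the open set where this bundle is trivial. In a global frame, the formal normalising frame of Lemma 1 below is $\gamma w^\nu$ with $\gamma\in G[[z]]$. Take $\delta$ at fixed $x$, and split
$$w^\nu[DQ+\Lambda\,Dz/z]=A'+Z$$
into its $dx$ part and its parameter part. Define
$$\Theta=\sum_i\operatorname{res}(A,\delta\gamma\,\gamma^{-1}),\qquad 
\mathcal H=-\sum_i\operatorname{res}(\gamma^{-1}d\gamma,Z)=\sum_jH_j\,\delta t_j,$$
where the $t_j$ are local coordinates on $\mathcal B$. For generic connections these are the forms of [ILP] and [JMU].

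**Theorem C.** *On $\mathcal M^*$ the following hold.*

(a) *$\Omega=-\delta\Theta$. Hence $2\pi\mathrm i\,\delta\Theta=\omega+\sum\varpi_i$.*

(b) *On each isomonodromic leaf $\mathcal H=\Theta$, and this form is closed. Thus $\delta\log\tau=\mathcal H$ locally defines a tau function.*

(c) *Suppose the eigenvalues of each $\operatorname{ad}\nu$ lie in $(-r,r)$, as can always be arranged for $GL_n$. Then the $H_j$ Poisson commute, and $\ker(\Omega-\delta\mathcal H)$ is a flat symplectic connection. In its local trivialisations, isomonodromy is the time-dependent Hamiltonian system with Hamiltonians $H_j=\partial\log\tau/\partial t_j$.*

Part (a) is the identity conjectured in [ILP], for arbitrary formal types. Part (c) gives the trivialisation predicted in [B1, Remark 7.1].

## 3. Formal theory and proof of Theorem A(a)

**Lemma 1.**

(i) *Equivalent adapted frames have the same $\Lambda$ and differ by $\exp\xi$ with $\xi\in\mathcal C^0$.*

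(ii) *Locally on $S$ there is an equivariant formal series $\hat F=1+O(w)$, with holomorphic coefficients, such that in the frame $\hat{\mathbf e}=\mathbf e\hat F$ the connection is*
$$A^0=dQ+L(w)\,dz/z,$$
*where $L$ is an equivariant $\mathfrak h$-valued polynomial. We call $\hat{\mathbf e}$ a marking.*

(iii) *Two markings differ by $\exp\xi$ with $\xi\in w\mathfrak h[[w]]$. In the nonresonant case there is a unique marking with $L=\Lambda$.*

*Proof.* (i) By (1), $\nabla\xi$ has at most a simple pole, with residue proportional to the difference of the $\Lambda$'s. Modulo holomorphic forms it equals $-[dQ,\xi]$, which is $\mathfrak h^\perp$-valued. So the difference vanishes and $[dQ,\xi]$ is holomorphic. This means $\xi\in\mathcal C^0$.

(ii) Let $j\ge1$ and $y_k\in\mathfrak g_k$. The gauge transformation $\exp\sum_ky_kw^{j+k}$ changes $B$ by
$$w^j\Big((j/r-\operatorname{ad}\Lambda)y_0+\sum_{k\ge1}\tfrac kr[Q_k,y_k]\Big)+O(w^{j+1}).$$
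Inductively we can remove the $\mathfrak h^\perp$-part of each coefficient. We can also remove the $\mathfrak h$-part for all large $j$, and for all $j\ge1$ in the nonresonant case. The corrections are equivariant and holomorphic in $s$.

(iii) Let $\nabla^0$ be the adjoint connection of $A^0$. On $\mathfrak g_k((w))$, $k\ge1$, it lowers the order by exactly $k$, relative to $dz/z$. By (1),
$$\nabla^0\xi=E(\operatorname{ad}\xi)^{-1}(L'-L)\,dz/z.$$
If the $\mathfrak h^\perp$-part of $\xi$ had finite order $j$, that of the right side would have order at least $j$, a contradiction. If $L=L'=\Lambda$ is nonresonant, then $\nabla^0\xi=0$ forces $\xi=0$. ∎

We record two facts from this proof.

(∗) $\nabla^0$ is injective on $\mathfrak h^\perp((w))$. If $L=\Lambda$ is nonresonant, it is also injective on equivariant elements of $w\mathfrak h[[w]]$.

By truncating $\log\hat F$ we obtain adapted frames with $\hat F=1+O(w^N)$, for any $N$.

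**Nondegeneracy.** The Serre dual complex $\mathcal D^0\to\mathcal D^1$ consists, at a pole, of the equivariant elements of
$$\mathcal D^0:\ w\mathfrak h\{w\}\oplus\mathfrak h^\perp\{w\},\qquad 
\mathcal D^1:\ \bigoplus_{k\geq 0}w^{-k-1}\mathfrak g_k\{w\}\,dw.$$
By Serre duality and the five lemma, integration pairs $\mathbb H^j(\mathcal C)$ perfectly with $\mathbb H^{2-j}(\mathcal D)$.

Now $\mathcal C\subset\mathcal D$, and the quotient is the equivariant part of
$$\bigoplus_{k\ge1}\ \bigoplus_{j=0}^kw^j\mathfrak g_k\longrightarrow\bigoplus_{k\ge1}\ \bigoplus_{j=0}^kw^{j-k-1}\mathfrak g_k\,dw.$$
The map is $-\operatorname{ad}(dQ+\Lambda\,dz/z)$. It is triangular with invertible diagonal blocks $k\operatorname{ad}Q_k$. So the inclusion is a quasi-isomorphism, and the pairing on $\mathbb H^1$ is nondegenerate.

**Definition of $\Omega$.** By admissibility, $[\xi,\delta Q]=O(w)$ for $\xi\in\mathcal C^0$. So by Lemma 1(i) the notion of extension does not depend on the adapted frame.

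Extensions exist locally on $S$. Take an adapted frame with $N$ large and put $\Xi=\delta Q$ near the pole, so that $\phi_u=(\delta_uB+[B,\delta_uQ])\,dz/z\in\mathcal C^1$. Complete this to a connection of type $(1,0)$ by a partition of unity.

Two extensions differ by a form $\xi$ with $\xi_u=O(w)$ and $\nabla\xi_u\in\mathcal C^1$. As in Lemma 1(i), $\xi_u\in\mathcal C^0$. Hence $\kappa$ is well defined and compatible with pullback. It is complex linear, by (3) for the extension just constructed. It vanishes on an isomonodromic family.

**Closedness.** We use fibre integration, as in [B1, §7]. For the extension just constructed, the curvature $\mathbb F$ is divisible by $dz$ near the poles. So the closed form $(\mathbb F\wedge\mathbb F)$ has compact support along the fibres. Since $\mathbb F$ vanishes on the fibres,
$$\Omega=-\frac1{4\pi\mathrm i}\int_{\text{fibre}}(\mathbb F\wedge\mathbb F).$$
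Thus $\Omega$ is closed. Being of type $(2,0)$, it is holomorphic. This proves Theorem A(a). ∎

For later use, let $\phi,\psi$ be $\nabla$-closed, and put $\phi'=\phi-\nabla\xi$ and $\psi'=\psi-\nabla\xi'$. Then
$$(\phi'\wedge\psi')-(\phi\wedge\psi)=d\big[(\xi',\phi)-(\xi,\psi')\big]. \tag{6}$$

## 4. Stokes data in families

The methods of this section are those of Hukuhara, Sibuya, Malgrange, Babbitt–Varadarajan [BV2] and Loday-Richaud [L]. For families of $GL_n$-connections see also [M]. We give proofs because a family admissible for $G$ need not be admissible for $GL_n$.

Take a marked family and a point $s_0\in S$ over $b_0$. Put $\lambda=\log z$ and $\theta=\operatorname{Im}\lambda\in\mathbb R$. Let $\Psi_L(\lambda)\in H$ be the entire solution of $\partial_\lambda\Psi_L=L(e^{\lambda/r})\Psi_L$ with $\Psi_L(0)=1$. Then $\Psi=e^Q\Psi_L$ solves $d\Psi=A^0\Psi$. By equivariance,
$$\Psi(\lambda+2\pi\mathrm i)=\sigma^{-1}\Psi(\lambda)h,\qquad h=\sigma\Psi_L(2\pi\mathrm i), \tag{7}$$
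and the same identity holds for $\Psi_L$. The element $h\in\sigma H$ is the formal monodromy. If $L=\Lambda$, then $h=\sigma e^{2\pi\mathrm i\Lambda}$.

Consider the leading terms of the nonzero $\alpha(Q)$ at $b_0$, along the ray $\theta$.

* Let $U_\theta$ be generated by the root groups for which this term has negative real part. We say that these roots *decay* at $\theta$.
* Let $\mathrm{Sto}_\theta$ be generated by those for which it is real and negative. Call $\theta$ *singular* if $\mathrm{Sto}_\theta\ne1$.

Both sets of roots are closed and lie in an open half-space. So both groups are unipotent, and as varieties they are the products of their root groups in any order [Bo, §14.4].

A holomorphic family of horizontal frames is *good at $\theta$* if it has the form $\mathbf eF\Psi$ with $F\sim\hat F$. Asymptotic expansions are always uniform on a sector about $\theta$ times a neighbourhood of $s_0$.

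**Lemma 2.** *Good frames at $\theta$ exist. They form a torsor under $U_\theta(\mathcal O_{S,s_0})$.*

*Proof.* The Borel–Ritt theorem with parameters, applied to $\log\hat F$, gives $F_1\sim\hat F$. With $t=-\log z$ we have $F_1^{-1}[A]=A^0+\rho\,dt$ and $\rho\sim0$. By (1) it suffices to find $\xi\sim0$ with
$$\nabla^0\xi=E(\operatorname{ad}\xi)^{-1}\rho\,dt,$$
and to take $F=F_1\exp\xi$.

Work on the convex region
$$|\operatorname{Im}(t-t_0)|\le\min\big(\varepsilon,\ \varepsilon'\operatorname{Re}(t-t_0)\big),\qquad \operatorname{Im}t_0=-\theta.$$
On each weight space of the centre of $\mathfrak h$, $\operatorname{ad}Q$ is a scalar $q$. There we invert $\nabla^0$ by
$$J\rho(t)=\int^t\operatorname{Ad}\big(\Psi(t)\Psi(t')^{-1}\big)\rho(t')\,dt'.$$
The kernel has norm at most $\exp(\operatorname{Re}(q(t)-q(t'))+C|t-t'|)$.

If $q\neq0$, admissibility gives $dq/dt=c(s)e^{kt/r}(1+o(1))$ with $c(s_0)\ne0$. Let $\beta=\arg(c(s_0)e^{kt_0/r})$, and choose the path as follows.

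* If $\cos\beta<0$, use the segment from $t_0$ to $t$.
* If $\cos\beta>0$ or $q=0$, use the horizontal ray from $+\infty$.
* If $\cos\beta=0$, choose the sign with $\operatorname{Re}(\pm\mathrm ie^{\mathrm i\beta})>0$. Come from $+\infty$ along $\operatorname{Im}(t'-t_0)=\pm\varepsilon$, then along a segment of slope $\pm\varepsilon'$.

Choose $\varepsilon'$ small, then $\varepsilon\ll\varepsilon'$. Then shrink $S$ and take $\operatorname{Re}t_0$ large. Now $\operatorname{Re}q$ is nonincreasing along every path. In the first case it decreases at rate at least $\mathrm{const}\cdot e^{k\operatorname{Re}t'/r}$.

Consequently $J$ is bounded in the norm $\|\rho\|_N=\sup e^{N\operatorname{Re}t}|\rho|$ for every large $N$. For fixed $N$ the bound is uniform as $\operatorname{Re}t_0\to\infty$, while $\|\rho\|_N\to0$. So $\xi\mapsto J(E(\operatorname{ad}\xi)^{-1}\rho)$ is a contraction on a small sup-norm ball of functions holomorphic in $(t,s)$. Its fixed point has finite norm for every $N$, so $\xi\sim0$.

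Two good frames differ by $K(s)\in G$ with $\Psi K\Psi^{-1}\sim1$. Since $\Psi_L$ has polynomial growth, this means $e^QKe^{-Q}\sim1$. That holds if $K\in U_\theta$.

Conversely, suppose it holds, and fix $s$ and a generic ray close to $\theta$. Looking at matrix entries between weight spaces shows that $e^{\tau y}Ke^{-\tau y}\to1$ as $\tau\to+\infty$, where $y=\operatorname{Re}Q(z)$ and $z$ is small on that ray. So $K(s)$ lies in the group of the roots decaying on that ray. Intersecting these groups for rays on the two sides of $\theta$ gives $K(s)\in U_\theta$ for $s$ near $s_0$. ∎

**Lemma 3.** *Let $R$ be a commutative $\mathbb C$-algebra. Let $\mathcal U$ be the subsheaf of the constant sheaf $G(R)$ on $\mathbb R$ with stalks $U_\theta(R)$. Every $\mathcal U$-torsor has a unique system of sections $\mathbf f_I$, indexed by the components $I$ of the set of nonsingular directions, such that $\mathbf f_I$ is defined near $\bar I$ and*
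$$\mathbf f_{I^-}=\mathbf f_{I^+}K_d,\qquad K_d\in\mathrm{Sto}_d(R),$$
*for the components $I^-,I^+$ to the left and right of each singular $d$.*

*Proof.* First suppose all nonzero $k_\alpha$ equal $k$. The decay intervals are then open intervals of radius $\ell=\pi r/2k$, centred at singular directions. For nonsingular $\theta$ we claim that there is exactly one section on $[\theta-\ell,\theta+\ell]$.

It is unique because no root decays on this whole closed interval. To construct it, continue a section from the left endpoint. Just to the left of a point $\tau$ the group is $U_\tau\,\mathrm{Sto}_{\tau-\ell}$. So multiplying our section by an element of $\mathrm{Sto}_{\tau-\ell}$ makes it extend across $\tau$. This element decays on $(\tau-2\ell,\tau)$, so the change is allowed on the part already covered. At the right endpoint no change is needed, since $\mathrm{Sto}_\theta=1$.

By uniqueness, these sections for $\theta\in I$ glue to a section $\mathbf f_I$. Neighbouring ones are both defined on $(d-\ell,d+\ell)$, so their ratio lies in $\mathrm{Sto}_d$. Conversely, in any system as in the lemma, the jump relations extend $\mathbf f_I$ to $[\theta-\ell,\theta+\ell]$ for $\theta\in I$. So the system is unique.

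In general write $\mathcal U=\mathcal U'\rtimes\mathcal U''$, where $\mathcal U'$ comes from the roots of largest pole order. Decompose $\mathrm{Sto}_d$ in the same way. The root groups of smaller order normalise every $U'_\theta$ and $\mathrm{Sto}'_d$.

By induction the quotient torsor has a unique system $\mathbf f''_I$, with jumps $K_d''$. The lifts of $\mathbf f''_I$ form a $\mathcal U'$-torsor near $\bar I$. Choose products $c_I$ of the $(K''_d)^{\pm1}$ with $c_{I^+}=K''_dc_{I^-}$. Let $u\in\mathcal U'$ act on the lifts over $I$ through $c_Iuc_I^{-1}$. Then the maps $\mathbf f\mapsto\mathbf f(K''_d)^{-1}$ glue these torsors into one $\mathcal U'$-torsor on $\mathbb R$. Its systems correspond bijectively to those of the original torsor, so the first case finishes the proof. ∎

Lemmas 2 and 3 give canonical frames $\mathbf f_I$ and Stokes factors $K_d$, holomorphic near $s_0$. By uniqueness and (7),
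$$\mathbf f_{I+2\pi}(\theta+2\pi)=\mathbf f_I(\theta)h.$$

At each pole choose a nonsingular $\theta_0$, with frame $\mathbf f_0$. Let $K_1,\dots,K_p$ be the Stokes factors in $(\theta_0,\theta_0+2\pi)$. Choose an interior base point, standard handle loops, and arcs to the poles arriving in the directions $\theta_0$.

A horizontal frame $\mathbf f_*$ at the base point continues along each arc to $\mathbf f_0C$. Normalise it by $C_1=1$. With suitably labelled handle holonomies $c_j,c_j'$ we have
$$[c_1,c_1']\cdots[c_g,c_g']\,\mu_1\cdots\mu_m=1,\qquad \mu=C^{-1}hK_p\cdots K_1C. \tag{8}$$
Fix a bound on $\deg L$. Let $M_{b_0}$ be the space of tuples $(L,C,K,c,c')$ satisfying (8) and $C_1=1$.

For $b$ near $b_0$, a singular direction $d$ may split into several. Their roots partition those of $d$, so multiplication identifies the product of their Stokes groups with $\mathrm{Sto}_d$. This identifies $M_b$ with $M_{b_0}$.

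This identification is compatible with taking Stokes data. Indeed, factorising $K_d(s)$ produces intermediate frames that are good near $d$, and by Lemma 3 they are the canonical frames at $s$. A change of paths or of $\theta_0$ replaces the data by fixed words in them. So the $M_b$ form a locally constant family $M\to\mathcal B$.

**An interpolated frame.** Let $\chi_d(\theta)$ pass smoothly from $1$ to $0$ in a small interval about $d$, periodically in $d$. Put $k_d=\exp(\chi_d\log K_d)$. Define $\tilde{\mathbf f}=\mathbf f_{I^+}k_d$ near $d$, and $\tilde{\mathbf f}=\mathbf f_I$ elsewhere.

By (7), the smooth frame $\tilde{\mathbf e}=\tilde{\mathbf f}\Psi^{-1}$ satisfies $\tilde{\mathbf e}(\zeta w)=\tilde{\mathbf e}(w)\sigma$. It differs from the holomorphic frames $\mathbf f_I\Psi^{-1}$ by factors asymptotic to $1$ with all derivatives.

**Proposition 4.** *Marked families have no nontrivial automorphisms. Their isomorphism classes over $S$ correspond bijectively to holomorphic lifts $S\to M$ of $S\to\mathcal B$.*

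*Proof.* An automorphism fixes the canonical frames, so it is trivial. If two families have the same data, there is an isomorphism on the punctured curves matching their canonical frames. In adapted frames it equals $F'_IF_I^{-1}\sim\hat F'\hat F^{-1}$. So it extends over $w=0$ and matches the markings.

It therefore suffices to prove existence locally on $S$. Relation (8) defines a family of local systems with frames $\mathbf f_I$, and hence a frame $\tilde{\mathbf e}$. In that frame the Dolbeault operator is $\bar\partial-\beta$. Here $\beta$ is smooth on the $w$-disc, equivariant, holomorphic in $s$, and vanishes to infinite order at $0$.

Solve $\bar\partial\xi=E(\operatorname{ad}\xi)^{-1}\beta$ with $\xi(0)=0$ by contraction on a disc of small radius $\varepsilon$. This works because the Cauchy transform, normalised to vanish at $0$, has sup norm $O(\varepsilon)$. The solution is equivariant and holomorphic in $s$, and it is smooth by elliptic regularity. Its Taylor series $\hat\xi$ does not involve $\bar w$.

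The frame $\mathbf e=\tilde{\mathbf e}\exp\xi$ is holomorphic, and $\mathbf f_I=\mathbf eF_I\Psi$ with $F_I\sim\hat F:=\exp(-\hat\xi)$. Hence $A=F_I[A^0]$ is meromorphic, with Laurent series $\hat F[A^0]$. Changing $\mathbf e$ by the exponential of a high truncation of $-\hat\xi$ makes it adapted. ∎

## 5. Proof of Theorem A(b)

Spell out (8) as a word $x_l\cdots x_1$ in the letters $c^{\pm1},c'^{\pm1},C^{\pm1},h,K$. Put $y_j=x_j\cdots x_1$ and $y_0=1$. Write $[x|y]=(x^{-1}\delta x\wedge\delta y\,y^{-1})$ and $Y(\lambda)=\Psi_L^{-1}\delta\Psi_L$. The forms in (5) are
$$\omega=-\frac12\sum_j[x_j|y_{j-1}],\qquad 
\varpi=\frac12\int_0^{2\pi\mathrm i}(Y\wedge\partial_\lambda Y)\,d\lambda. \tag{9}$$

The identity $[x|y]+[xy|z]=[x|yz]+[y|z]$ allows us to regroup the word. Each commutator then contributes the form of the fused double. Each pole contributes the fission form
$$-\tfrac12\Big([C^{-1}|hK_p\cdots K_1C]+[h|K_p\cdots K_1C]+\sum_j[K_j|K_{j-1}\cdots K_1C]\Big).$$
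The remaining terms are the fusion terms. So $\omega$ is the form of [B3, BY].

**Step 1: a model at the poles.** Write the parameter part of a connection on the total space, in a given frame, as $\Xi=-X$. In a horizontal frame, (3) becomes $\phi_u=dX_u$. Multiplying the frame on the right by $x$ changes $X$ by
$$X\mapsto\operatorname{Ad}_{x^{-1}}X+x^{-1}\delta x. \tag{10}$$

On $0<|z|\le\varepsilon$ choose a smooth function $\tilde\lambda$ such that $\tilde\lambda-\log z$ is single-valued and vanishes near $0$. On $|z|=\varepsilon$, let $\tilde\lambda$ be $0$ from $\theta_0$ until past the last interpolation interval, and then run to $2\pi\mathrm i$.

Define a model connection by $X=Y(\tilde\lambda)$ in the frame $\tilde{\mathbf f}$. It is single-valued by (7) and (10). Continue it smoothly over the rest of the curve, with $X=0$ at the base point in the frame $\mathbf f_*$.

Near $z=0$ the model has $\Xi=\delta Q$ in the frame $\tilde{\mathbf e}$. For any $N$ there is an adapted frame with $\tilde{\mathbf e}=\mathbf e(1+O(|w|^N))$, and this estimate survives the derivatives $z\partial_z$, $\bar z\partial_{\bar z}$ and $\delta$. So the model differs from the extension of §3 by a form $\xi$ with $\xi=O(|w|)$ and $\nabla\xi=O(|dz/z|)$. The boundary terms from (6) therefore tend to zero, and the model computes $\Omega$.

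On the punctured disc the model's integrand vanishes. Indeed, in the horizontal frame $\mathbf f_{I^+}$ we have
$$X=\operatorname{Ad}_{k_d}Y-\delta k_d\,k_d^{-1}\in Y+\operatorname{Lie}\mathrm{Sto}_d.$$
The space $\operatorname{Lie}\mathrm{Sto}_d$ is isotropic and orthogonal to $\mathfrak h$. So the integrand is $(dY_u\wedge dY_v)$. This is zero, because both factors are multiples of $d\tilde\lambda$.

**Step 2: the polygon.** We follow the cutting method of [AMM, K]. Remove the discs and cut along the chosen paths to obtain a polygon. Express $X$ in the frame $\mathbf f_*$ on the polygon.

For a path $X$ in $\mathfrak g\otimes T_s^*S$, call $\frac12\int(X\wedge dX)\in\bigwedge^2T_s^*S$ its *area*. Traverse the boundary so that the circles run anticlockwise about the poles. This is opposite to the boundary orientation. By Stokes' theorem, $-2\pi\mathrm i\,\Omega$ is the area of the resulting loop.

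Divide the boundary into one edge for each letter $x_j$. These are the sides of the cuts, the arcs crossing single singular directions, and on each circle the final arc where $\tilde\lambda$ varies.

At each vertex, $X$ vanishes in the reference frame there, which is $\mathbf f_*$ or one of the $\mathbf f_I$. At the $j$th vertex the continued frame $\mathbf f_*$ equals the reference frame times $y_j$. By (10), the value of $X$ there is $X_j=y_j^{-1}\delta y_j$.

The closed polygon with vertices $X_j$ has area
$$\tfrac12\sum_j(X_{j-1}\wedge X_j)=-\tfrac12\sum_j[x_j|y_{j-1}]=\omega.$$
It remains to add, for each edge, the area of the loop formed by its path and its chord. The area of a loop is invariant under the affine maps (10), so we may compute it in any horizontal frame.

* The two sides of a cut give the same loop with opposite orientations. They cancel.
* On an arc crossing $d$, the path in the frame $\mathbf f_{I^+}$ lies in the isotropic space $\operatorname{Lie}\mathrm{Sto}_d$. The area is zero.
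* On the final arc, the path in the local canonical frame is $Y(\lambda)$, with $\lambda$ running from $0$ to $2\pi\mathrm i$. Since $Y(0)=0$, the chord contributes nothing. The area is $\varpi$.

This proves (5). ∎

## 6. Proof of Theorem A(c)

**Lemma 5.**

(i) *A marked family with locally constant data is isomonodromic. Its flat extension is $DQ+L\,Dz/z$ in the frame $\hat{\mathbf e}$.*

(ii) *Suppose an extension satisfies $\phi_u=0$, and $\Xi_u=\delta_uQ$ in each frame $\hat{\mathbf e}$. Then the data have zero derivative along $u$.*

(iii) *In an isomonodromic family over a simply connected base, a marking at one point extends to a marking with locally constant data.*

*Proof.* (i) The transitions between canonical frames are constant. So declaring these frames parallel in all directions defines a flat holomorphic connection. In an adapted frame with $N$ large, its parameter part is $\delta F_IF_I^{-1}+F_I\,\delta Q\,F_I^{-1}$. This has the same expansion $\delta Q+O(w)$ in every direction. It is therefore meromorphic, with that Laurent series.

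(ii) In the frame $\hat{\mathbf e}$ we have $0=\phi_u=\delta_uL\,dz/z$. Let $X_I\in\mathfrak g$ be the value of $X_u$ in the frame $\mathbf f_I$; it is constant because $dX_u=0$. The hypothesis gives $\operatorname{Ad}_\Psi X_I\sim0$. So $X_I\in\operatorname{Lie}U_\theta$ for $\theta\in\bar I$. By (10),
$$X_{I^-}-\operatorname{Ad}_{K_d^{-1}}X_{I^+}=K_d^{-1}\delta_uK_d\in\operatorname{Lie}\mathrm{Sto}_d.$$
Thus, over $R=\mathbb C[\epsilon]/\epsilon^2$, both $\mathbf f_I$ and $\mathbf f_I(1+\epsilon X_I)$ are systems as in Lemma 3. Uniqueness gives $X_I=0$.

Since $C_1=1$, $X_u$ also vanishes in the frame $\mathbf f_*$. By (10), every letter has zero derivative.

(iii) In a local marking, write the flat extension as $A^0+\delta Q+\xi$ with $\xi=O(w)$. Flatness gives $\nabla^0\xi_u=\delta_uL\,dz/z$, so $\xi$ is $\mathfrak h$-valued by (∗). As $\delta Q$ is central in $\mathfrak h$, the connection $\delta-\xi$ is flat.

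Integrate it order by order in $w$, starting from $1$ at a point. This gives a marking with $\xi=0$ and $L$ constant. By Lemma 1(iii), such a marking can be given any prescribed value at a point, and that value determines it. So these local markings glue over a simply connected base. Their data are locally constant by (ii). ∎

To prove Theorem A(c), mark the initial connection and take the horizontal section of $M$ through its data. Proposition 4 and Lemma 5(i) give an isomonodromic family over $\mathcal B$. Lemma 5(iii) and Proposition 4 give uniqueness.

With parameters, a local marking on $S$ gives a holomorphic map $S\times\mathcal B\to M$, and hence a family. By Theorem A(a), its two-form is closed and annihilates the $\mathcal B$-directions. It is therefore pulled back from $S$. ∎

## 7. Proof of Theorem B

Take $L=\Lambda$, and let $\mathcal M\subset M$ be the open set where all $\Lambda_i$ are nonresonant. By Lemma 1 and Proposition 4 it classifies nonresonant families. It is locally a product over $\mathcal B$.

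By (∗), a nonresonant connection has no nonzero horizontal germ in $\mathcal D^0$ at a pole. Hence $\mathbb H^0(\mathcal C)=0$, and by duality $\mathbb H^2(\mathcal C)=0$.

**Smoothness.** We show that each map $(C,K,\Lambda)\mapsto\mu$ is a submersion. Let $y\in\mathfrak g$ be orthogonal to the image of $\mu^{-1}\delta\mu$. Varying $C$ gives $\operatorname{Ad}_\mu y=y$. So $y$ defines a single-valued horizontal section $\xi$ on the punctured disc.

For $\psi\in\mathcal C^1$, the local family $A+\tau\psi$ has holomorphic Stokes data by §4. Write $\mathbf f_*=\mathbf e\Phi$, with $\Phi$ fixed at one point. Variation of constants gives $\mu^{-1}\partial_\tau\mu=\oint\Phi^{-1}\psi\Phi$. Thus $\oint(\xi,\psi)=0$ for all $\psi\in\mathcal C^1$. This means $\xi\in\mathcal D^0$, so $y=0$.

Relation (8) therefore cuts out a manifold. The group $G$ acts freely on it by changing $\mathbf f_*$, with global slice $C_1=1$.

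Each root has $k_\alpha$ singular directions in an interval of length $2\pi r$, and $\mathrm{Sto}_{d+2\pi}=\sigma^{-1}\mathrm{Sto}_d\,\sigma$. So the Stokes groups in one turn have total dimension $\frac1r\sum k_\alpha$. This gives the stated dimension.

**The tangent space.** Suppose $\kappa(u)=0$. We can change the extension so that $\phi_u=0$. In the frame $\hat{\mathbf e}$ write $\Xi_u=\delta_uQ+\xi$ with $\xi=O(w)$. Then $\nabla^0\xi=\delta_u\Lambda\,dz/z$. Taking the $\mathfrak h$-part of the residue gives $\delta_u\Lambda=0$, and then (∗) gives $\xi=0$. By Lemma 5(i) and (ii), $\ker\kappa$ is exactly the horizontal distribution of $M$.

So $\kappa$ is injective on vertical vectors. To see that it is bijective, we count dimensions. The sheaf $\mathcal C^0$ is contained in $\frac z{dz}\mathcal C^1$, and the quotient at a pole is the equivariant part of
$$\mathfrak h\oplus\bigoplus_{k\ge1}\bigoplus_{j=1}^kw^j\mathfrak g_k.$$

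The dimension of the equivariant part of $w^j\mathfrak g_k$ has period $r$ in $j$, with mean $\dim\mathfrak g_k/r$. It also has period $k$, by the isomorphism $\operatorname{ad}(Q_kw^{-k})$. So the quotient has length $\dim\mathfrak h^\sigma+\frac1r\sum k_\alpha$. Riemann–Roch now gives
$$\dim\mathbb H^1=\deg\mathcal C^1-\deg\mathcal C^0=\dim\mathcal M_b.$$

By Theorem A(a), $\Omega$ is symplectic on the fibres, and its kernel is the horizontal distribution. That distribution is flat and complete because $M$ is locally constant. It preserves $\Omega$ because $\Omega$ is closed. Lemma 5 identifies its horizontal sections with the isomonodromic families.

**Every connection occurs.** We use the formal reduction theorem [BV1, §9]. For $A\in\mathfrak g((z))dz$, there are $r$ and $F\in G((w))$ such that
$$F^{-1}[A]=dQ+R\,dz/z,\qquad Q\in w^{-1}\mathfrak t[w^{-1}],\quad R\in\mathfrak h.$$

Conjugate by $H$ so that the semisimple part of $R$ lies in $\mathfrak t$. Apply a $\mathbb Q$-linear projection $\mathbb C\to\mathbb Q$ to its coordinates in a basis of cocharacters. This gives a rational cocharacter $R'$ commuting with $R$. Enlarge $r$ and replace $F$ by $Fz^{R'}$. The residue becomes $\Lambda=R-R'$, and $\operatorname{ad}\Lambda$ has no nonzero rational eigenvalue on $\mathfrak{gl}_n$.

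The series $\sigma=F(w)^{-1}F(\zeta w)$ satisfies $d\sigma=A^0(w)\sigma-\sigma A^0(\zeta w)$. Its blocks between different exponential factors vanish, by comparing orders. The remaining blocks are constant, by the condition on $\Lambda$. So $\sigma\in G$ is constant, $\sigma^r=1$, and $Q$ and $\Lambda$ are equivariant.

Choose a cocharacter $\nu$ with $\zeta^\nu=\sigma$. Then $Fw^{-\nu}\in G((z))$. Approximate it to high order by a convergent element $F_0$, by truncating its coordinates in a translate of the big cell. The frame $F_0w^\nu$ is adapted and nonresonant. ∎

## 8. Proof of Theorem C

If $\xi=O(w)$ is equivariant, then $\operatorname{Ad}_{w^\nu}\xi$ is a series in $z$ with exponents greater than $-1$, hence holomorphic. This justifies the extension of the bundle and the assertion $\gamma\in G[[z]]$. The trivial bundle on $\mathbb P^1$ is rigid. So $\mathcal M^*$ is open, and global frames exist locally on it. The forms $\mathcal H$ and $\Theta$ do not depend on the global frame, the latter because $\sum\operatorname{res}A=0$.

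Let $\chi_i$ be cutoff functions equal to $1$ near the poles. Consider cocycles $\phi=\alpha-\nabla\sum\chi_i\Xi_i$ and $\phi'=\alpha'-\nabla\sum\chi_i\Xi'_i$. Here $\alpha,\alpha'$ are holomorphic away from the poles, and $\Xi_i,\Xi_i'$ are meromorphic germs. Identity (6) gives
$$\langle\phi,\phi'\rangle=\sum\operatorname{res}\big[(\Xi,\phi')-(\Xi',\alpha)\big]. \tag{11}$$
Only finitely many terms enter a residue. We may therefore compute with formal series in place of their high truncations.

**(a)** Put $\eta=\delta\gamma\,\gamma^{-1}$, $W=\operatorname{Ad}_\gamma Z$ and $\beta=\operatorname{Ad}_\gamma\delta A'$. Near a pole, the extension of §3 is given in the global frame by
$$\Xi=\eta+W,\qquad \delta A=\nabla\eta+\beta,\qquad \phi=\beta-\nabla W.$$
Cutting off $\Xi$ lets us apply (11) with $\alpha=\delta_uA$.

After conjugation by $(\gamma w^\nu)^{-1}$, the form $W$ lies in $w^{-1}\mathfrak g[w^{-1}]$. The forms $\phi$, $\beta$ and $\operatorname{Ad}_\gamma A'$ then lie in $\mathfrak g[w^{-1}]dx/z$. So $W$ has zero residue pairing with all three. Integrating by parts gives
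$$\operatorname{res}(\Xi_u,\phi_v)=\operatorname{res}\big[(\eta_u,\beta_v)+(\nabla\eta_u,W_v)\big],$$
$$\operatorname{res}(\Xi_v,\delta_uA)=\operatorname{res}\big[(\eta_v,\delta_uA)+(\nabla\eta_u,W_v)\big].$$

Subtract, use $\beta_v=\delta_vA-\nabla\eta_v$, and note that $\eta$ is holomorphic. We obtain
$$\Omega(u,v)=-\sum\operatorname{res}\big[(\delta_uA,\eta_v)-(\delta_vA,\eta_u)+(A,[\eta_u,\eta_v])\big]=-\delta\Theta(u,v).$$

**(b)** On a leaf, $\Theta$ is closed by (a). By Lemma 5(i), the parameter part $\Xi$ of the flat extension is rational in $x$, with expansion $\eta+W$ at each pole. The residue theorem gives $\sum\operatorname{res}(A,\Xi)=0$. Hence
$$\Theta=-\sum\operatorname{res}(A,W)=-\sum\operatorname{res}(A'+\gamma^{-1}d\gamma,Z)=\mathcal H.$$

**(c)** As in [BM, BHH], we relate the Hamiltonians to spectral invariants. Fix a time $t_j$. Let $\dot a$ be the derivative of the pole position, and $\dot Q$ the derivative of $Q$ at fixed $w$. Then $Z(\partial_j)=\operatorname{Ad}_{w^\nu}\dot Q-\dot aA'/dx$.

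By the strict bound on $\nu$, a one-form holomorphic in $z$ stays holomorphic in $w$ after applying $\operatorname{Ad}_{w^{-\nu}}$. Hence
$$\mathcal A:=\operatorname{Ad}_{\gamma w^\nu}^{-1}A=dQ+(\Lambda+\nu/r)\,dz/z+\text{holomorphic}.$$
Discarding terms without residue, we get
$$H_j=\sum\operatorname{res}\Big[-(\mathcal A,\dot Q)+\tfrac12\dot a\,(A,A/dx)\Big].$$

As in Lemma 1(ii), solve order by order for an equivariant $\xi\in\bigoplus_{k\ge1}w^k\mathfrak g_k[[w]]$ such that $\operatorname{Ad}_{\exp\xi}\mathcal A$ is $\mathfrak h$-valued. The coefficient of $w^k$ in its $\mathfrak g_k$-component depends only on $Q$ and $\nu$. We have
$$(\operatorname{Ad}_{\exp\xi}\mathcal A-\mathcal A,\ \dot Q)=-\big(E(\operatorname{ad}\xi)\mathcal A,\ [\xi,\dot Q]\big).$$
Here $[\xi,\dot Q]$ is holomorphic and $\mathfrak h^\perp$-valued. So the residue of this expression is $-\operatorname{res}(\nu\,dw/w+\frac12[\xi,dQ],[\xi,\dot Q])$, which depends only on the point of $\mathcal B$.

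Put $V=\operatorname{Ad}_{\gamma w^\nu\exp(-\xi)}\dot Q\in\mathfrak g((z))$. It commutes with $A$, and $\operatorname{res}(\mathcal A,\dot Q)$ equals $\operatorname{res}(A,V)$ up to a function on $\mathcal B$. Along a fibre, $V$ varies by conjugation, so $(A,\delta V)=0$. Thus for vertical $v$,
$$\delta_vH_j=\sum_i\operatorname{res}(\delta_vA,R_{ji}),\qquad R_{ji}=\dot a_iA/dx-V_i,\qquad [A,R_{ji}]=0.$$

Let $R_j$ be the sum over $i$ of the principal parts of the $R_{ji}$. Then $P_{ji}=R_{ji}-R_j$ has no pole at $a_i$. Define
$$\psi_j=[A,R_j]-\nabla\sum_i\chi_iP_{ji}.$$
Near $a_i$ it equals $-dP_{ji}$, so it is a cocycle.

By (11), integration by parts and the residue theorem,
$$\langle\psi_j,\kappa(v)\rangle=\sum_i\operatorname{res}\big[(P_{ji},\delta_vA)+(dP_{ji},\eta_v)\big]=\delta_vH_j.$$
So the vertical vector field $v_j$ with $\kappa(v_j)=[\psi_j]$ is the Hamiltonian vector field of $H_j$. Applying (11) again,
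$$\langle\psi_j,\psi_k\rangle=-\sum_i\operatorname{res}\big(R_{ki}-R_k,\ [A,R_j]\big)=0.$$
The terms with $R_{ki}$ vanish because $[A,R_{ki}]=0$. Those with $R_k$ sum to zero by the residue theorem. Hence the $H_j$ Poisson commute.

Let $\partial_j$ now denote the isomonodromic lift of $\partial/\partial t_j$. By (b), $\partial_jH_k=\partial_kH_j$. Together with $v_j(H_k)=0$, this shows that the fields $\partial_j-v_j$ lie in the kernel of the closed form $\Omega_0=\Omega-\delta\mathcal H$.

Since $\Omega_0$ is nondegenerate on the fibres, these fields span its kernel. The kernel is therefore a flat symplectic connection. In its local trivialisations $\Omega_0$ is a fixed symplectic form, and
$$\Omega=\Omega_0+\sum_j\delta H_j\wedge\delta t_j.$$
The kernel of this form is the stated Hamiltonian system. ∎

## References

[AMM] A. Alekseev, A. Malkin, E. Meinrenken, *Lie group valued moment maps*, J. Differential Geom. 48 (1998).

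[B1] P. Boalch, *Symplectic manifolds and isomonodromic deformations*, Adv. Math. 163 (2001); arXiv:2002.00052.

[B2] P. Boalch, *Quasi-Hamiltonian geometry of meromorphic connections*, Duke Math. J. 139 (2007).

[B3] P. Boalch, *Geometry and braiding of Stokes data; fission and wild character varieties*, Ann. of Math. 179 (2014).

[BHH] M. Bertola, J. Harnad, J. Hurtubise, *Hamiltonian structure of rational isomonodromic deformation systems*, J. Math. Phys. 64 (2023).

[BK] M. Bertola, D. Korotkin, *Tau-functions and monodromy symplectomorphisms*, arXiv:1910.03370.

[BM] M. Bertola, M. Y. Mo, *Isomonodromic deformation of resonant rational connections*, arXiv:nlin/0510011.

[Bo] A. Borel, *Linear Algebraic Groups*, 2nd ed., Springer, 1991.

[BS] C. Bremer, D. Sage, *Isomonodromic deformations of connections with singularities of parahoric formal type*, Comm. Math. Phys. 313 (2012).

[BV1] D. Babbitt, V. Varadarajan, *Formal reduction theory of meromorphic differential equations: a group theoretic view*, Pacific J. Math. 109 (1983).

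[BV2] D. Babbitt, V. Varadarajan, *Local moduli for meromorphic differential equations*, Astérisque 169–170 (1989).

[BY] P. Boalch, D. Yamakawa, *Twisted wild character varieties*, arXiv:1512.08091.

[DRY] J. Douçot, G. Rembado, D. Yamakawa, *Twisted local G-wild mapping class groups*, arXiv:2504.01701.

[I] M. Inaba, *Moduli space of factorized ramified connections and generalized isomonodromic deformation*, SIGMA 19 (2023), 013.

[IK] M. Inaba, A. Komyo, *Moduli space of irregular singular λ-connections and the relative symplectic form*, arXiv:2610.40352.

[ILP] A. Its, O. Lisovyy, A. Prokhorov, *Monodromy dependence and connection formulae for isomonodromic tau functions*, arXiv:1604.03082.

[IS] M. Inaba, M.-H. Saito, *Moduli of unramified irregular singular parabolic connections on a smooth projective curve*, Kyoto J. Math. 53 (2013).

[JMU] M. Jimbo, T. Miwa, K. Ueno, *Monodromy preserving deformation of linear ordinary differential equations with rational coefficients I*, Physica D 2 (1981).

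[K] I. Krichever, *Isomonodromy equations on algebraic curves, canonical transformations and Whitham equations*, Mosc. Math. J. 2 (2002).

[L] M. Loday-Richaud, *Stokes phenomenon, multisummability and differential Galois groups*, Ann. Inst. Fourier 44 (1994).

[M] T. Mochizuki, *Wild harmonic bundles and wild pure twistor D-modules*, Astérisque 340 (2011).

[Y] D. Yamakawa, *Fundamental two-forms for isomonodromic deformations*, J. Integrable Syst. 4 (2019).
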